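\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bM}{\mathbf{m}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\Lie}{\mathsf{L}}
\newcommand{\reach}{\rightsquigarrow}
\DeclareMathOperator{\dv}{div}

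\begin{document}

\title{Controllability of hydroelastic and capillary waves with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary Euler equations with vorticity, in two and three dimensions, under an elastic sheet or with surface tension. We prove that an exterior pressure acting on any non-empty open set, during any positive time, steers the free surface and its velocity exactly to any smooth target. At the same time it carries out any volume-preserving rearrangement of the fluid with arbitrary precision. There is no smallness assumption and no geometric control condition, and the vorticity is arbitrary away from the bottom. Kelvin's circulation theorem is therefore the only obstruction to approximate controllability.
\end{abstract}

\maketitle

\section{Introduction}

We study an incompressible inviscid fluid whose upper surface carries an elastic sheet or surface tension. The flow is periodic in the horizontal variable $x\in\T^d$, $d\in\{1,2\}$, and it is not assumed to be irrotational. At time $t$ the fluid fills $\Omega_{\eta(t)}$, where
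\[
\Omega_\eta=\{(x,y)\in\T^d\times\R:\ -b\le y\le\eta(x)\},\qquad 0<b<\infty .
\]
Write $\Gamma_\eta=\{y=\eta(x)\}$, $N=(-\nabla\eta,1)$ and $J=|N|$. The velocity $v$ solves
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&v_t+v\cdot\nabla v+\nabla p=0,\quad \dv v=0&&\text{in }\Omega_{\eta},\\
&\eta_t=v\cdot N,\quad p=\bE(\eta)+P_{ext}&&\text{on }\Gamma_{\eta},\\
&v_{d+1}=0&&\text{on }\{y=-b\}.
\end{aligned}\right.
\end{equation}
Here $p$ is the pressure plus $gy$, and the exterior pressure $P_{ext}$ is the control. The restoring force $\bE(\eta)$ is the $L^2$ gradient of
\[
\int_{\T^d}\Big(\frac g2\eta^2+\tau J+\frac\sigma2\kappa^2J\Big)dx,\qquad \kappa=\dv(J^{-1}\nabla\eta),
\]
where $g,\tau,\sigma\ge0$ and $\tau+\sigma>0$. For $\sigma>0$ this is the \textbf{hydroelastic wave} model of Toland and Plotnikov--Toland \cite{To,PT}, with a massless sheet. For $\sigma=0$ it is the gravity-capillary water wave system.

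The control of linearized water waves goes back to Reid and Russell \cite{RR}. Alazard, Baldi and Han-Kwan \cite{ABH} proved that small irrotational gravity-capillary waves are exactly controllable by a localized pressure when $d=1$. Zhu \cite{Zhu} treated higher dimensions under the geometric control condition, which requires every geodesic to meet the control region. Wan and Yang \cite{WY} proved exact controllability of small irrotational hydroelastic waves for $d=1$, and suggested reaching large data through stabilization. Haus and Pasquali \cite{HP} recently obtained local exact controllability of two-dimensional gravity-capillary waves with constant vorticity. For stabilization, see \cite{Al,LY,DZ}.

In all these works the flow is determined by two functions on the surface. We know of no controllability result for \eqref{Euler} with non-constant vorticity. In a fixed domain, Coron \cite{Co} and Glass \cite{Gl} proved that the Euler equations are controllable from the boundary, and Glass and Horsin \cite{GH1,GH2} approximately prescribed the motion of a curve or surface of particles. There the fluid is allowed to cross the boundary. In \eqref{Euler} no fluid enters or leaves, and by Kelvin's theorem the circulation along every material loop is conserved, whatever the control.

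The question is whether this is the only obstruction. There are three difficulties.
\begin{enumerate}
\item The vorticity is an infinite-dimensional unknown. In the system linearized at rest, the control has no effect on it.
\item For large data there is no lower bound on the lifespan. It is not even clear that some control produces a smooth solution on the given time interval.
\item For $d=2$ a general open set misses some geodesics. Capillary waves linearized at rest can then fail to be exactly controllable \cite[Appendix A]{Zhu}.
\end{enumerate}

\subsection{The main result}

A \emph{surface} is a smooth function $\eta>-b$ with zero mean. A \emph{state} $(\eta,v)$ consists of a surface and a smooth divergence-free field on $\Omega_\eta$, tangent to the bottom, whose vorticity vanishes in some neighborhood of the bottom. For $d=1$ the vorticity may be any constant there.

A \emph{rearrangement} $\Phi:\Omega_{\eta_0}\to\Omega_{\eta_1}$ is the endpoint of a smooth family of volume-preserving diffeomorphisms $\Phi_s:\Omega_{\eta_0}\to\Omega_{\eta_s}$, $0\le s\le1$, with $\Phi_0=\mathrm{id}$. Any two surfaces are joined by a rearrangement, for instance by the potential flow driven by the segment between them. The flow map of a smooth solution from $(\eta_{in},v_{in})$ to $(\eta_{end},v_{end})$ is a rearrangement satisfying
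\begin{equation}\label{Kelvin}
\oint_{\Phi(\mathcal C)}v_{end}\cdot dl=\oint_{\mathcal C}v_{in}\cdot dl\qquad\text{for every closed curve }\mathcal C\subset\Omega_{\eta_{in}} .
\end{equation}
Our main result is a converse.

\begin{theorem}\label{t:Main}
Let $d\in\{1,2\}$, $T>0$, and let $\omega\subset\T^d$ be a non-empty open set. Let $(\eta_{in},v_{in})$ and $(\eta_{end},v_{end})$ be states, and let $\Phi:\Omega_{\eta_{in}}\to\Omega_{\eta_{end}}$ be a rearrangement satisfying \eqref{Kelvin}. Let $n\in\mathbb N$, $\e>0$, and let $\Omega'\subset\Omega_{\eta_{in}}$ be a compact set that does not meet the bottom.

Then there exists $P_{ext}\in C([0,T];C^\infty(\T^d))$, supported in $[0,T]\times\omega$ and vanishing at $t=0,T$, such that \eqref{Euler} has a unique solution with initial state $(\eta_{in},v_{in})$ which is $C^1$ in $t\in[0,T]$ and smooth in space, and the following hold.
\begin{enumerate}
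\item The surface and its velocity are reached exactly:
\[
\eta(T)=\eta_{end},\qquad \eta_t(T)=v_{end}\cdot N .
\]
\item The velocity field and the flow map $\Phi^v_T$ of $v$ satisfy
\[
\|v(T)-v_{end}\|_{C^n(\Omega_{\eta_{end}})}+\|\Phi^v_T-\Phi\|_{C^n(\Omega')}<\e .
\]
\item If $v_{in}$ is irrotational, or if $d=1$ and its vorticity is constant, then $v(T)=v_{end}$.
\end{enumerate}
\end{theorem}

Given the initial state, one may choose freely the surface $\eta_{end}$, the normal velocity $v_{end}\cdot N$ of zero mean, and the rearrangement $\Phi$. These determine a unique $v_{end}$ satisfying \eqref{Kelvin}. So (1) is global exact controllability of the free surface above a rotational flow. In (3), condition \eqref{Kelvin} only says that the two states have the same vorticity and the same circulations along the bottom. The flow map cannot in general be prescribed exactly, since for an irrotational flow it is real analytic in the interior.

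\begin{corollary}
Fix $\omega$ and an initial state.
\begin{enumerate}
\item For every $T>0$, the $C^\infty$ closure of the set of states reachable at time $T$ equals the closure of the set of states that satisfy \eqref{Kelvin} for some rearrangement.
\item There is a pressure supported in $[0,\infty)\times\omega$ for which the solution exists and is smooth in space for all $t\ge0$.
\end{enumerate}
\end{corollary}

The first assertion combines Theorem \ref{t:Main} with Kelvin's theorem. The second follows by applying Theorem \ref{t:Main} on consecutive unit intervals. In three dimensions it says that a pressure on a small piece of the surface can prevent every singularity, including one caused by vortex stretching inside the fluid.

For smooth data in finite depth, part (3) of the theorem removes the smallness assumption from \cite{ABH,WY,Zhu} and from the constant vorticity result of \cite{HP}, and it removes the geometric control condition from \cite{Zhu}. Unlike those papers, we do not treat data of finite regularity or estimate the cost, and our controls are large. The assumption on the vorticity near the bottom is used because potential flows extend by reflection across a flat bottom, so they cannot undo a shear there.

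\subsection{Ideas of the proof}

We describe the vorticity by Clebsch variables, that is, by scalars transported by the flow. The proof has four steps.

\begin{enumerate}
\item \emph{A local pressure imitates a global one.} Two opposite impulses $\pm\Lambda z$, with $z$ supported in $\omega$, separated by a time $\Lambda^{-2}$, leave an impulse quadratic in $z$. Outside $\omega$ it equals $\frac12J^{-2}(G(\eta)z)^2$, where $G(\eta)$ is the Dirichlet--Neumann operator, and by Runge approximation it is essentially arbitrary. The use of quadratic terms is due to Agrachev and Sarychev \cite{AS}, and this scaling appears in \cite{Ne}. The Runge property is the analogue for $G(\eta)$ of that of Ghosh, Salo and Uhlmann \cite{GSU}.

\item \emph{Potential flows stir the fluid.} A fast motion of the surface drives an almost potential flow. The Stokes drift of such flows generates all incompressible motions away from the bottom. This gives approximate controllability of the full state.

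\item \emph{The surface is bent to remove trapped rays.} We construct a surface with an escape vector field, in the sense of Yao \cite{Yao}, outside $\omega$. It is made with one Nash corrugation, in the form used in \cite{LP}. Following Coron's return method \cite{Co}, we linearize along a trajectory through this surface. A localized damping is then regularizing, as for the Benjamin--Ono equation in \cite{LLR}. This controls the linearized surface up to a compact error.

\item \emph{The error is removed.} The reference pressure is chosen nowhere differentiable in time, which gives the linearized control map a dense range. This device is close to the observable noises of \cite{KNS}. We conclude with the Nash--Moser--H\"ormander theorem of Baldi and Haus \cite{BH}, as in \cite{BHM,WY}.
\end{enumerate}

Section \ref{s:Lin} reformulates and linearizes \eqref{Euler}, and Section \ref{s:Well} treats the Cauchy problem. Sections \ref{s:Obs} and \ref{s:Control} prove controllability of the linearized surface. Section \ref{s:Approx} carries out steps (1) and (2), and Section \ref{s:Full} completes the proof. The appendix contains the operator estimates and the Nash--Moser--H\"ormander theorem.

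\section{Linearized waves with vorticity}\label{s:Lin}

We fix a non-empty open set $\omega_0\Subset\omega$ and $\chi\in C_c^\infty(\omega)$ equal to $1$ on $\omega_0$, and we write $P=-P_{ext}$. Let $r=2$ if $\sigma>0$, let $r=1$ otherwise, and put $\mu=r+\frac12$. The $L^2(\T^d)$ product is $(\cdot,\cdot)$.

Functions on $\Omega_\eta$ are identified with functions on $S=\T^d\times[-b,0]$ through
\[
\Sigma_\eta(x,y')=\big(x,\ y'+(1+y'/b)\eta(x)\big).
\]
The symbols $\nabla$ and $D_t=\p_t+v\cdot\nabla$ refer to the physical variables, and $\nabla_S$ to those of $S$. Let $H\psi$ be the harmonic function equal to $\psi$ on $\Gamma_\eta$, with zero normal derivative on the bottom. Put $G\psi=G(\eta)\psi=N\cdot\nabla H\psi|_{\Gamma_\eta}$. Let $\mathbb P$ be the Leray projection onto divergence-free fields tangent to the whole boundary of $\Omega_\eta$.

The unknown $\psi$, its variations and their equations are understood modulo constants, and we use representatives with zero mean. We do not write the corresponding projection, which differs from the identity by a smoothing operator of rank one.

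\subsection{Clebsch formulation}

The unknown is $u=(\eta,\psi,\bc)$, where $\bc=(c_j)$ is a finite family of functions on $S$. It defines the velocity
\begin{equation}\label{vDef}
v=\nabla H\psi+\mathbb P\bM,\qquad \bM=\bM_0+\sum_{j=1}^{j_0}c_{2j-1}\nabla c_{2j},\qquad \bM_0=(U_0+\varpi y,\,0).
\end{equation}
Here $U_0\in\R^d$ and $\varpi\in\R$ are fixed, and the term $\varpi y$ is absent if $d=2$. Components $c_j$ with $j>2j_0$ are passive markers. We write $V$ for the horizontal part of $v|_{\Gamma_\eta}$.

Every state has this form, with $\bc$ vanishing near the bottom. Indeed, for suitable $U_0$ and $\varpi$, the field $v-\bM_0$ is the gradient of a periodic function near the bottom. After subtracting the gradient of a cut-off of this function, it vanishes there. A partition of unity then writes it as a finite sum $\sum c_{2j-1}\nabla c_{2j}$. Finally we take $\psi=G^{-1}(v\cdot N)$.

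The kinematic condition and the transport equation $D_t\bc=0$ read
\begin{equation}\label{F13}
\eta_t=F_1(u):=G\psi,\qquad \bc_t=F_3(u):=-\tilde v\cdot\nabla_S\bc ,
\end{equation}
where $\tilde v=(D\Sigma_\eta)^{-1}\big(v-(0,(1+y'/b)G\psi)\big)$ is tangent to $\p S$.

To derive the equation for $\psi$, identify vector fields with one-forms and let $\Lie$ denote the Lie derivative. For every divergence-free $Y$ tangent to the bottom,
\begin{equation}\label{m0}
\Lie_Y\bM_0=\nabla\pi_Y,\qquad \pi_Y=Y\cdot\bM_0-\varpi\int_{-b}^yY_1\,dy .
\end{equation}
Write $v=\bM+\nabla\phi$. Then $\phi|_{\Gamma_\eta}=\psi-\Theta(\eta,\bc)$, where $\Theta$ is the trace of the potential of $(1-\mathbb P)\bM$. If \eqref{F13} holds, then $\p_t+\Lie_v$ annihilates each $c_{2j-1}\nabla c_{2j}$. Since $(\p_t+\Lie_v)v=D_tv+\frac12\nabla|v|^2$, we obtain
\[
D_tv=-\nabla p,\qquad p=\tfrac12|v|^2-\pi_v-D_t\phi .
\]
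The dynamic boundary condition thus becomes $\psi_t=F_2(u)+P$, where
\[
F_2(u)=\Theta'(\eta,\bc)[F_1,F_3]-V\cdot\nabla(\psi-\Theta)+\big(\tfrac12|v|^2-\pi_v\big)\big|_{\Gamma_\eta}-\bE(\eta).
\]
Hence every solution of
\begin{equation}\label{Sys}
u_t=F(u)+(0,P,0)
\end{equation}
gives a solution of \eqref{Euler}. Conversely, given a solution of \eqref{Euler}, transport $\bc$ by its flow. By Kelvin's theorem and \eqref{m0}, $v-\bM$ remains a gradient, so \eqref{vDef} and \eqref{Sys} hold.

The maps $F_1$ and $F_3$ are affine in $\psi$. The map $F_2$ is a polynomial of degree two in $\psi$, with quadratic part
\[
Q(\eta)[\psi]=\big(\tfrac12|\nabla H\psi|^2-\nabla_xH\psi\cdot\nabla\psi\big)\big|_{\Gamma_\eta}.
\]
In particular,
\begin{equation}\label{Qout}
Q(\eta)[z]=\tfrac12J^{-2}(Gz)^2\qquad\text{outside the support of }z .
\end{equation}

We also use the system obtained by replacing $\bM$ with $\delta\bM$, $|\delta|\le1$, and call it the $\delta$-system. The substitution $(\eta,\psi,\bc,P)(t)\mapsto(\eta,-\psi,\bc,P)(-t)$ exchanges $\delta=1$ and $\delta=-1$. All our arguments apply to both signs, so they can also be run backward in time.

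\subsection{Reduction of the linearized operator}

To treat impulses and changes of time scale together, we consider
\begin{equation}\label{SysRho}
u_t=\rho(t)F(u)+(0,P,0),\qquad 0\le\rho\le\Lambda^{-2},
\end{equation}
where $\Lambda\ge1$ and $\rho$ is measurable. Let $\mH^a$ be the space of pairs with zero mean in $H^{a+r}(\T^d)\times H^{a+\frac12}(\T^d)$. We write $\|\cdot\|_a$ for the norms of $\mH^a$, of $H^a(S)$, and of their product. A \emph{path} is a function $u$ which is Lipschitz in $t\in[0,T]$ with values in $C^\infty$; it need not be a solution. We measure it by
\[
|u|_a=1+\operatorname*{ess\,sup}_t\Big(\|(\eta,\Lambda^{-1}\psi,\bc)\|_a+\|(\Lambda\eta_t,\psi_t,\Lambda\bc_t)\|_a\Big).
\]
Constants may depend on $T$, on the level $a$ of the estimate, on a lower bound for $\eta+b$, and on a bound for one fixed norm of this family. They do not depend on $\Lambda$, $\rho$ or $\delta$. A linear operator $\mathcal T$ depending on $u$ is \emph{tame of order $\gamma$} if, for some $a_0$ and $\ell$,
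\begin{equation}\label{Tame}
\|\mathcal Tf\|_a\lesssim\|f\|_{a+\gamma}+|u|_{a+\ell}\|f\|_{a_0+\gamma}\qquad\text{for all }a\ge a_0 .
\end{equation}
We increase $a_0$ and $\ell$ finitely many times without comment.

The Hessian $\bE'(\eta)$ is a symmetric elliptic differential operator of order $2r$. Choose a constant $c_0$ such that $K=\bE'(\eta)+c_0$ is coercive on $H^r$. Let $|\xi|_\eta$ be the norm dual to the metric $|dx|^2+d\eta^2$. The principal symbols of $G$ and $K$ are
\begin{equation}\label{Symbols}
\lambda_G=J|\xi|_\eta,\qquad \lambda_K=\sigma_rJ^{-1}|\xi|_\eta^{2r},\qquad \sigma_1=\tau,\quad\sigma_2=\sigma .
\end{equation}
For $U=(h,w)$ put
\[
AU=(Gw,-Kh),\qquad \mV U=(\dv(Vh),V\cdot\nabla w).
\]

Let $(V_\psi,B_\psi)=\nabla H\psi|_{\Gamma_\eta}$. To a variation $\dot u=(h,\dot\psi,\dot\bc)$ we associate the \textbf{good unknowns} $\mY(u)\dot u=(U,\bs)=(h,w,\bs)$, where
\begin{equation}\label{Good}
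w=\dot\psi-B_\psi h+G^{-1}\dv\big((V-V_\psi)h\big),\qquad \bs=\dot\bc-(1+y'/b)\,h\,\p_y\bc .
\end{equation}
Thus $\mY^{\pm1}=I\pm\mathcal N$, where $\mathcal N$ acts only on $h$, has order zero, and is affine in $\psi$.

\begin{lemma}\label{t:Reduction}
For any path $u$, the equation $\dot u_t-\rho F'(u)\dot u=f$ is equivalent to
\begin{equation}\label{Lin}
\left\{\begin{aligned}
&\mL_0U+\mR_{12}\bs=f_1,\qquad \mL_0:=\p_t+\rho(\mV-A)+\mR_{11},\\
&\bs_t+\rho\,\tilde v\cdot\nabla_S\bs+\mR_{21}U+\mR_{22}\bs=f_2,
\end{aligned}\right.
\end{equation}
where $(f_1,f_2)=\mY f$ and the $\mR_{ij}$ are tame of order zero. If $\rho=\Lambda=1$, so is $\p_t\mR_{12}$.
\end{lemma}

\begin{proof}
By \eqref{Good}, $\bs$ is the variation of $\bc$ at a fixed physical point. Let $\dot v$ and $\dot p$ be the variations of $v$ and $p$ in the same sense. We vary the identity $v|_{\Gamma_\eta}\cdot N=G\psi$. Using $\dv V=-\p_yv\cdot N$ on the left and the shape derivative formula of \cite{La} on the right, we find
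\[
\dot v\cdot N-\dv(Vh)=G(\dot\psi-B_\psi h)-\dv(V_\psi h).
\]
Thus $\dot v\cdot N=Gw$. Moreover $\dot v$ is divergence-free and tangent to the bottom, and it differs from the variation of $\bM$ by a gradient. Hence
\begin{equation}\label{vdot}
\dot v=\nabla Hw+\mathbb P\sum_{j}\big(s_{2j-1}\nabla c_{2j}-s_{2j}\nabla c_{2j-1}\big).
\end{equation}
So $(U,\bs)\mapsto\dot v$ is tame of order zero.

Put $\mathcal M(u)=\big(\mY'(u)[F(u)]+\mY(u)F'(u)\big)\mY(u)^{-1}$. Then
\begin{equation}\label{Conj}
\mY\big(\p_t-\rho F'(u)\big)\mY^{-1}=\p_t-\rho\mathcal M(u)-\mathcal N'(u)[u_t-\rho F(u)] .
\end{equation}
To compute $\mathcal M$, note that for every smooth $u$ the curve $u+tF(u)$ satisfies \eqref{Euler} with $P_{ext}=0$, and $D_t\bc=0$, at time $t=0$. We differentiate these identities with respect to $u$. It follows that $\mathcal M(h,w,\bs)$ is the time derivative of $(h,w,\bs)$ given by
\begin{gather*}
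h_t+\dv(Vh)=Gw,\qquad \bs_t+\tilde v\cdot\nabla_S\bs=-\dot v\cdot\nabla\bc,\\
D_t\dot v+\dot v\cdot\nabla v+\nabla\dot p=0,\qquad \dot p|_{\Gamma_\eta}=\bE'(\eta)h-h\,\p_yp .
\end{gather*}
Write $\dot p=H(\dot p|_{\Gamma_\eta})+p_0$. Then $-\Delta p_0=2\operatorname{tr}(\nabla v\nabla\dot v)$, with $p_0=0$ on $\Gamma_\eta$ and $\p_yp_0=0$ on the bottom. The normal component of the equation for $\dot v$ gives
\[
(\p_t+V\cdot\nabla)Gw+G\big(\bE'(\eta)h-h\,\p_yp\big)=\dot v\cdot(\p_t+V\cdot\nabla)N-N\cdot(\dot v\cdot\nabla v+\nabla p_0).
\]
By elliptic regularity and the trace theorem, the right side is a tame map of $\dot v\in H^a(S)$ into $H^{a-\frac12}(\T^d)$. By Lemma \ref{t:DN}, $[\p_t+V\cdot\nabla,G]$ has order one. Applying $G^{-1}$ and using \eqref{vdot}, we conclude that
\[
\mathcal M(U,\bs)=\big((A-\mV)U,\ -\tilde v\cdot\nabla_S\bs\big)+\text{terms of order zero}.
\]

These terms are polynomials of degree at most two in $\psi$, so their products with $\rho$ are tame uniformly in $\Lambda$. The three components of $u_t-\rho F(u)$ have sizes $\Lambda^{-1}$, $1$, $\Lambda^{-1}$, and $\mathcal N$ is affine in $\psi$. So the last term of \eqref{Conj} is also uniformly tame of order zero. It acts only on $h$. Therefore $\mR_{12}$ is $\rho$ times an operator built from $u(t)$ by products, traces and elliptic solution operators, which gives the last assertion.
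\end{proof}

\section{Well-posedness of the linear and full systems}\label{s:Well}

We include in the energy estimate the localized damping
\[
\mD(h,w)=\big(0,\ \chi|D|^{\frac12}(\chi w)\big),
\]
multiplied by a bounded function $\theta(t)\ge0$. Write $[f]_a=\|f\|_a+|u|_{a+\ell}\|f\|_{a_0}$.

\begin{lemma}\label{t:Energy}
For smooth data, \eqref{Lin} has a unique smooth solution, and for $a\ge a_0$,
\[
\|(U,\bs)(t)\|_a\lesssim[(U,\bs)(0)]_a+\int_0^t[(f_1,f_2)]_a\,dt' .
\]
The same holds for $\mL_0U=f_1$ and, backward in time, for $\mL_0U=\theta\mD U+f_1$.
\end{lemma}

\begin{proof}
The product $\langle U,U'\rangle=(Kh,h')+(Gw,w')$ is equivalent to that of $\mH^0$, and $A$ is antisymmetric for it. The operator $K\dv(V\cdot)-V\cdot\nabla K$ has order $2r$. The operators $\p_tG$ and $GV\cdot\nabla-\dv(VG\,\cdot)$ have order one, by Lemma \ref{t:DN}. So any solution of
\begin{equation}\label{Weq}
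W_t+\rho(\mV-A)W=\theta\mD W+f
\end{equation}
satisfies
\begin{equation}\label{EnergyId}
\Big|\frac d{dt}\langle W,W\rangle-2\theta\langle\mD W,W\rangle\Big|\lesssim\|W\|_0\big(\|W\|_0+\|f\|_0\big).
\end{equation}
If $W_2$ is the second component of $W$, G\aa rding's inequality gives
\begin{equation}\label{Dissip}
\langle\mD W,W\rangle\ge c\|\chi W_2\|^2_{H^{3/4}}-C\|W\|_0^2 .
\end{equation}
Thus the damping has the good sign backward in time.

Let $a=k\mu$ with $k$ even, so that $a$ is an integer, and take $a_0$ of the same form. By Lemma \ref{t:Powers}, $W=A^kU$ solves \eqref{Weq} with
\begin{equation}\label{Source}
\|f\|_0\lesssim[U]_a+[\bs]_a+[f_1]_a ,
\end{equation}
where $\theta=0$ for \eqref{Lin} and $\bs=0$ for the other two equations. By the same lemma, $\|W\|_0$ and $\|U\|_a$ are comparable up to $|u|_{a+\ell}\|U\|_0$. Since $\tilde v$ is tangent to $\p S$, the usual transport estimate gives
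\[
\frac d{dt}\|\bs\|_a\lesssim[U]_a+[\bs]_a+[f_2]_a .
\]
Gronwall's inequality proves the estimate first for $a=a_0$ and then for every larger $a=k\mu$. Interpolation of the propagator, as in Appendix \ref{s:Tame}, gives all real $a\ge a_0$.

Solutions of \eqref{Weq} are obtained by adding to its left side the viscosity $-\e A^2$, which is nonnegative and commutes with $A$. The transport equation is solved by characteristics. The bounded terms $\mR_{ij}$ are then included by Duhamel iteration.
\end{proof}

The next proposition is all that we need about the nonlinear Cauchy problem.

\begin{proposition}\label{t:Stability}
There is an integer $p_*$ with the following property. Consider a sequence of problems \eqref{SysRho} on $[0,T]$, with parameters $\rho_n,\Lambda_n,\delta_n$, pressures $P_n\in L^\infty(0,T;C^\infty)$ and smooth initial data $u_n^0$. Let $\bar u_n$ be paths such that $\bar\eta_n+b$ is bounded below and $\sup_n|\bar u_n|_a<\infty$ for every $a$. Suppose that
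\[
\Lambda_n^{p_*}\big(\p_t\bar u_n-\rho_nF(\bar u_n)-(0,P_n,0)\big)\to0,\qquad \Lambda_n^{p_*}\big(u_n^0-\bar u_n(0)\big)\to0
\]
in $L^\infty(0,T;C^\infty)$ and in $C^\infty$ respectively. Then for large $n$ the problem has a unique smooth solution $u_n$, and $u_n-\bar u_n\to0$ in $C([0,T];C^\infty)$.
\end{proposition}

\begin{proof}
Let $u$ and $u+\dot u$ be smooth solutions of the same problem. By Taylor's formula and \eqref{Second}, $\dot u$ solves the equation linearized at $u$, with a source bounded at level $a$ by $C\|\dot u\|_{a+m}\|\dot u\|_m$. For $a\ge m$ this is at most $C'\|\dot u\|_a$. Lemma \ref{t:Energy} and Gronwall's inequality give $\dot u=0$.

For existence, apply Theorem \ref{t:Nash} to
\[
\dot u\mapsto\big(\p_t(\bar u_n+\dot u)-\rho_nF(\bar u_n+\dot u),\ \dot u(0)\big).
\]
Lemmas \ref{t:Reduction} and \ref{t:Energy} give a tame right inverse of the derivative on a ball of radius $c/\Lambda_n$. The parameter $\Lambda_n$ enters only through the weights in $|u|_a$, through $\mY^{\pm1}$, and through the polynomial dependence of $F$ on $\psi$. So for every large $m$ the hypotheses hold with $L=C_m\Lambda_n^{p_0}$, where $p_0$ does not depend on $m$. Take $p_*=3p_0$. For large $n$ we obtain a smooth solution, and $u_n-\bar u_n\to0$ at level $3m$. By uniqueness, $u_n$ does not depend on $m$.
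\end{proof}

Taking $\bar u_n$ constant and $\rho_n\to0$, and rescaling time, we obtain local existence for \eqref{Sys}. Taking for $\bar u_n$ a fixed solution, we obtain continuous dependence on the initial data.

\section{Observability of the linearized system}\label{s:Obs}

In this section and the next, $\rho=\Lambda=1$.

\subsection{A surface without trapped rays}

We call a vector field $X$ on $\T^d$ an \emph{escape field} for $\eta$ if
\begin{equation}\label{Escape}
\zeta\cdot\p_\zeta X+\p_\zeta\eta\;\p_\zeta(X\cdot\nabla\eta)>0\qquad\text{for all }x\notin\omega_0,\ \zeta\in\R^d\setminus\{0\},
\end{equation}
where $\p_\zeta=\zeta\cdot\nabla$. The left side is half the Lie derivative along $X$ of the metric $|dx|^2+d\eta^2$. For fixed $X$, the condition is open in $\eta\in C^2$.

\begin{lemma}\label{t:Escape}
There is a surface $\eta_*$ that has an escape field.
\end{lemma}

\begin{proof}
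For $d=1$, take $\eta_*=0$ and a periodic $X$ with $X'=1$ outside $\omega_0$.

Let $d=2$. Put $e=(1,j)$ and $k=(-j,1)$, where the integer $j$ is so large that every closed line $x+\R e$ meets a fixed disc compactly contained in $\omega_0$. Take $0\le\chi_0\in C_c^\infty(\omega_0)$, positive on that disc. Its average $\bar\chi_0$ along these lines is positive, and $1-\chi_0/\bar\chi_0$ has zero average on each of them. So there is a smooth $\varrho>0$ with $\p_e\varrho=1-\chi_0/\bar\chi_0$. In particular $\p_e\varrho=1$ outside $\omega_0$. For small $\alpha>0$, the quadratic form
\[
q_0(\zeta)=(k\cdot\zeta)^2+\alpha(e\cdot\zeta)\,\p_\zeta\varrho
\]
is positive definite outside $\omega_0$, because its second term is positive where the first vanishes.

For a large integer $M$, set
\[
f=\frac2M\sqrt\varrho\,\sin(Mk\cdot x),\qquad Y=\frac{\varrho}{2M}\sin(2Mk\cdot x)\,k .
\]
For $|\zeta|=1$,
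\[
\tfrac12(\p_\zeta f)^2-\zeta\cdot\p_\zeta Y=\varrho\,(k\cdot\zeta)^2+O(M^{-1}).
\]
Since $e\cdot k=0$, the error is still $O(M^{-1})$ after applying $\p_e$. Take for $\eta_*$ the function $\e f$ minus its mean, and put
\[
X=e+\e^2(\alpha\varrho\,e-\p_eY).
\]
Outside $\omega_0$, the left side of \eqref{Escape} equals $\e^2\big(q_0(\zeta)+O(M^{-1})\big)+O_M(\e^4)$. We choose $M$ large and then $\e$ small.
\end{proof}

\subsection{Observability and smoothing}

Suppose that a fixed $X$ satisfies \eqref{Escape} for $\eta(t)$, with a uniform lower bound, for all $t$ in a closed interval $I\subset(0,T)$ of positive length. Fix $0\le\theta\in C_c^\infty(0,T)$ equal to $1$ on $I$. Constants may now depend on these data.

\begin{lemma}\label{t:Smoothing}
Let $U^\flat$ solve $\mL_0U^\flat=\theta\mD U^\flat$ with $U^\flat(T)=U_T$. Then the map $U_T\mapsto U^\flat(0)$ is tame of order $-\frac14$.
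\end{lemma}

\begin{proof}
We first show that every solution $W=(h,w)$ of \eqref{Weq} satisfies
\begin{equation}\label{Observe}
\int_I\|W\|_{\frac14}^2\,dt\lesssim\int_I\|\chi w\|_{H^{3/4}}^2\,dt+\sup_I\big(\|W\|_0^2+\|f\|_0^2\big).
\end{equation}
We use the bracket $\{a_1,a_2\}=\p_\xi a_1\cdot\p_xa_2-\p_xa_1\cdot\p_\xi a_2$. The function
\[
\mathfrak q=-\{X\cdot\xi,\ \log|\xi|_\eta\}
\]
is the left side of \eqref{Escape}, evaluated at the unit vector of the metric that is dual to $\xi$. So $\mathfrak q>0$ outside $\omega_0$. Choose $C_1$ such that $2r\mathfrak q+C_1\chi^2>0$ everywhere.

Put $\mathfrak z=|\xi|_\eta^{1/2}X\cdot\xi$. Let $Z=Z_a+Z_s$ be a real pseudo-differential operator such that $Z_a$ is antisymmetric with principal symbol $i\mathfrak z$, and $Z_s$ is symmetric of order $\frac12$ with principal symbol
\[
\tfrac12\big(C_1\chi^2|\xi|_\eta^{1/2}-\{\mathfrak z,\log J\}\big).
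\]
By \eqref{Symbols}, the operators $KZ+Z^*K$ and $-(ZG+GZ^*)$ have principal symbols
\begin{equation}\label{Positive}
\lambda_K|\xi|_\eta^{1/2}(2r\mathfrak q+C_1\chi^2)\qquad\text{and}\qquad\lambda_G|\xi|_\eta^{1/2}(\mathfrak q-C_1\chi^2).
\end{equation}

The operators $Z$, $\p_tZ$ and $[\dv(V\cdot),Z]$ have order $\frac32$. Hence $|(w,Zh)|\lesssim\|W\|_0^2$, and \eqref{Weq} gives
\begin{align*}
-2\frac d{dt}(w,Zh)={}&\big((KZ+Z^*K)h,h\big)-\big((ZG+GZ^*)w,w\big)\\
&+O\big(\|W\|_0^2+\|f\|_0^2+\|\chi w\|_{H^{3/4}}\|h\|_{H^{5/4}}\big).
\end{align*}
The last error comes from the damping, and $\|h\|_{H^{5/4}}\le\|W\|_{1/4}$. The first symbol in \eqref{Positive} is positive. The second becomes positive after adding a large multiple of $\chi^2|\xi|^{3/2}$. G\aa rding's inequality and integration over $I$ give \eqref{Observe}.

Now take $W=A^kU^\flat$, with $k$ even and $a=k\mu\ge a_0$. By Lemma \ref{t:Energy} and \eqref{Source}, $\|W\|_0+\|f\|_0\lesssim[U_T]_a$. Integrating \eqref{EnergyId} and using \eqref{Dissip}, we bound the first term on the right of \eqref{Observe} by $C[U_T]_a^2$. So there is $t_*\in I$ with $\|W(t_*)\|_{1/4}\lesssim[U_T]_a$. By Lemma \ref{t:Powers}, $\|U^\flat(t_*)\|_{a+1/4}\lesssim[U_T]_a$. Lemma \ref{t:Energy} carries this bound from $t_*$ back to $0$. Interpolation gives the remaining levels.
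\end{proof}

\section{Controllability of the linearized system}\label{s:Control}

Let $\bar u$ be a smooth solution of \eqref{Sys} on $[0,T]$, with pressure $\bar P\in C([0,T];C^\infty)$. We make two assumptions.
\begin{enumerate}
\item[(H1)] At some time, $\bar\eta$ has an escape field.
\item[(H2)] On some interval $[T',T]$ we have $\bar P=\beta(t)z_0(x)$, where $\beta$ is continuous and nowhere differentiable, and $0\le z_0\in C_c^\infty(\omega)$ is not zero.
\end{enumerate}
By (H1), Lemma \ref{t:Smoothing} applies to all paths near $\bar u$, with the same $X$, $I$ and $\theta$.

A \emph{control} is a function $q(t,x)$ which is Lipschitz in $t$, smooth in $x$, and compactly supported in $(0,T)\times\omega$. Given a path $u$ and a control $q$, solve
\[
\dot u_t=F'(u)\dot u+(0,q,0),\qquad\dot u(0)=0,
\]
and put $\mE_uq=U(T)$. In \eqref{Lin} this corresponds to $f_1=(0,q)$ and $f_2=0$. By \eqref{Good}, prescribing $U(T)$ is the same as prescribing $(h,\dot\psi)(T)$.

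\begin{lemma}\label{t:Antilocal}
Let $\eta$ be a surface and let $\nu$ be a distribution on $\T^d$. If $\nu$ and $G(\eta)\nu$ vanish on the same non-empty open set, then $\nu=0$.
\end{lemma}

\begin{proof}
By local boundary regularity, $H\nu$ is smooth up to the corresponding piece of $\Gamma_\eta$, and its Cauchy data vanish there. Its extension by zero across this piece is harmonic. By analyticity $H\nu=0$, so its trace $\nu$ is zero.
\end{proof}

\begin{lemma}\label{t:Dense}
The range of $\mE_{\bar u}$ is dense in every $\mH^a$.
\end{lemma}

\begin{proof}
Let $l_T$ be a continuous linear form that depends only on $(h,\dot\psi)$ and annihilates $\dot u(T)$ for every control. Let $l_t$ be its composition with the propagator of $\dot u_t=F'(\bar u)\dot u$ from $t$ to $T$. For every $C^1$ curve $Y(t)$ of smooth variations, $l_t(Y(t))$ is $C^1$, and
\begin{equation}\label{Adjoint}
\frac d{dt}l_t(Y)=l_t\big(Y_t-F'(\bar u)Y\big).
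\end{equation}

Write $\hat z=(0,z,0)$, and let $z\in C_c^\infty(\omega)$. Duhamel's formula gives $l_t(\hat z)=0$ for all $t$. By \eqref{Adjoint}, $l_t(F'\hat z)=0$. We apply \eqref{Adjoint} once more. Since $\bar u_t=F+\beta\hat z_0$ on $[T',T]$, we get there
\[
l_t\big(F''[F,\hat z]-F'F'\hat z\big)+\beta(t)\,l_t\big(F''[\hat z_0,\hat z]\big)=0 .
\]
Both expressions $l_t(\cdots)$ are $C^1$ in $t$, and $\beta$ is nowhere differentiable. Therefore
\begin{equation}\label{Bracket}
l_t\big(F''[\hat z_0,\hat z]\big)=0\qquad\text{on }[T',T].
\end{equation}

Consider the distribution $\nu_t:q\mapsto l_t(\hat q)$, which vanishes on $\omega$. Only the second component of $F''[\hat z_0,\hat z]$ is nonzero. By \eqref{Qout}, it equals $J^{-2}(Gz_0)(Gz)$ near $\T^d\setminus\omega$. Since $G$ is symmetric, \eqref{Bracket} says that $G\big(J^{-2}(Gz_0)\nu_t\big)$ vanishes on $\omega$. Lemma \ref{t:Antilocal} gives $(Gz_0)\nu_t=0$. By Hopf's lemma, $Gz_0<0$ outside $\omega$, so $\nu_t=0$.

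Thus $l_t(\hat q)=0$ on $[T',T]$ for every smooth $q$. In particular $l_T$ depends only on $h$. By \eqref{Adjoint}, we also have $l_T(F'\hat q)=0$. The first component of $F'\hat q$ is $Gq$, which is an arbitrary smooth function of zero mean. Hence $l_T=0$.
\end{proof}

\begin{lemma}\label{t:Parametrix}
For $u$ near $\bar u$, define the control $q=\Psi^0_uU_T$ by $(0,q)=\theta\mD U^\flat$, with $U^\flat$ as in Lemma \ref{t:Smoothing}. Then $\mE_u\Psi^0_u-I$ is tame of order $-\frac14$.
\end{lemma}

\begin{proof}
Let $(U,\bs)$ be the solution of \eqref{Lin} produced by $q$. Then $(U-U^\flat,\bs)$ solves \eqref{Lin} with initial value $(-U^\flat(0),0)$ and sources $f_1=0$, $f_2=-\mR_{21}U^\flat$. By Lemma \ref{t:Energy}, the map $U_T\mapsto(U,\bs)$ is tame of order zero. By the transport equation, $U_T\mapsto\bs_t$ is tame of order one.

We remove the coupling with the vorticity by setting
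\[
\widehat U=U-U^\flat-A^{-1}\mR_{12}\bs .
\]
Then
\[
\mL_0\widehat U=-(\p_t+\mV+\mR_{11})\big(A^{-1}\mR_{12}\bs\big),\qquad\widehat U(0)=-U^\flat(0).
\]
As functions of $U_T$, the source has order $1-\mu\le-\frac12$ by Lemma \ref{t:Reduction}, and the initial value has order $-\frac14$ by Lemma \ref{t:Smoothing}. By Lemma \ref{t:Energy}, $U(T)-U_T=\widehat U(T)+A^{-1}\mR_{12}\bs(T)$ has order $-\frac14$.
\end{proof}

\begin{proposition}\label{t:RightInverse}
For all paths $u$ close to $\bar u$ in one fixed norm, $\mE_u$ has a right inverse which is tame of finite order, with uniform constants. Its values are supported in a fixed compact subset of $(0,T)\times\omega$.
\end{proposition}

\begin{proof}
Fix a large $a_1$. By Lemma \ref{t:Parametrix}, $\mE_{\bar u}\Psi^0_{\bar u}$ is Fredholm of index zero on $\mH^{a_1}$. By Lemma \ref{t:Dense}, there are controls $q_i$ whose images under $\mE_{\bar u}$ form a basis of a complement of its range. Choose continuous linear forms $l_i$ on $\mH^{a_1}$ dual to a basis of its kernel, and put
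\[
\Psi_u^1=\Psi_u^0+\sum_il_i(\cdot)\,q_i,\qquad \mK_u=\mE_u\Psi_u^1-I .
\]
Then $\mK_u$ is tame of order $-\frac14$, and $I+\mK_{\bar u}$ is invertible on $\mH^{a_1}$.

The operators $\mK_u$ are uniformly bounded from $\mH^{a_1}$ to $\mH^{a_1+1/4}$. Lemma \ref{t:Energy}, applied to differences, shows that the solutions of our linear systems depend Lipschitz continuously on $u$, with a fixed loss of derivatives. So if $a_1$ is large enough, $\mK_u\to\mK_{\bar u}$ in the norm of maps $\mH^{a_1}\to\mH^0$ as $u\to\bar u$. By interpolation, the convergence holds in the norm of maps $\mH^{a_1}\to\mH^{a_1}$. Hence $(I+\mK_u)^{-1}$ is uniformly bounded on $\mH^{a_1}$ for $u$ near $\bar u$.

If $U+\mK_uU=f$ with $f$ smooth, then $U$ is smooth by bootstrapping, and
\[
\|U\|_a\lesssim\|f\|_a+\|U\|_{a-\frac14}+|u|_{a+\ell}\|f\|_{a_1}.
\]
The middle term is absorbed by interpolation. Thus $\Psi_u^1(I+\mK_u)^{-1}$ is the required right inverse.
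\end{proof}

\section{Approximate controllability of the full system}\label{s:Approx}

A \emph{controlled trajectory} of duration $T$ is a smooth solution of \eqref{Sys} with $P\in C_c^\infty((0,T)\times\omega)$. For $T\ge0$, we write $u\reach_Tu'$ if there are controlled trajectories starting at $u$ whose durations tend to $T$ and whose endpoints tend to $u'$ in $C^\infty$. This relation is closed under limits in $(T,u')$. By continuous dependence on the initial data, $u\reach_Tu'$ and $u'\reach_{T'}u''$ imply $u\reach_{T+T'}u''$.

\subsection{Pressures on the whole surface}

\begin{lemma}\label{t:Impulse}
For every smooth $u$ and every $q\in C^\infty(\T^d)$, we have $u\reach_0u+(0,q,0)$.
\end{lemma}

\begin{proof}
Write $u=(\eta_0,\psi_0,\bc_0)$.

\emph{Step 1: $q=z\in C_c^\infty(\omega)$.} Let $\vartheta$ increase from $0$ to $1$ on $[0,1]$, with $\vartheta'\in C_c^\infty(0,1)$. The path $u+(0,\vartheta z,0)$ solves \eqref{SysRho} with $\rho=\e$ and $P=\vartheta'z$, up to an error $O(\e)$. Proposition \ref{t:Stability}, with $\Lambda=1$, gives exact solutions that converge to it as $\e\to0$. In the time variable $\e t$, they are controlled trajectories of duration $\e$.

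\emph{Step 2: $q=Q(\eta_0)[z]$ with $z\in C_c^\infty(\omega)$.} Take $\Lambda=\e^{-1}$, $\rho=\e^2$ and $P=0$ on $[0,1]$, with initial value $u+(0,\Lambda z,0)$. Put $\psi=\Lambda z+\varphi$. By the polynomial structure of $F$, the system \eqref{SysRho} becomes
\[
(\eta,\bc)_t=\e\,F^\flat_\e(\eta,\varphi,\bc),\qquad \varphi_t=Q(\eta)[z]+\e\,F^\sharp_\e(\eta,\varphi,\bc),
\]
where $F_\e^\flat$ and $F^\sharp_\e$ are smooth maps, polynomial in $\e$.

This system has a formal power series solution in $\e$, with leading term $(\eta_0,\psi_0+tq,\bc_0)$. At each order one finds first the coefficient of $(\eta,\bc)$ and then that of $\varphi$, by integrating known smooth functions in time. Truncating the series gives a path with error $O(\e^{p_*+1})$. Its norms $|\cdot|_a$ are bounded, since $(\eta,\bc)_t=O(\e)$ and $\psi_t=O(1)$.

Proposition \ref{t:Stability} gives a free solution of duration $\e^2$ in the original time. Its endpoint is $u_\e+(0,\Lambda z,0)$, where $u_\e\to u+(0,q,0)$. For fixed $\e$, we use Step 1 to add $\Lambda z$ at the start and to remove it at the end. Thus $u\reach_{\e^2}u_\e$, and we let $\e\to0$.

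\emph{Step 3: general $q$.} Since $\psi$ is defined modulo constants, we may assume $q>0$. Suppose that a distribution $\nu$ annihilates $(1-\chi)Gz$ for all $z\in C_c^\infty(\omega_0)$. Then $(1-\chi)\nu$ and its image under $G$ vanish on $\omega_0$, so $(1-\chi)\nu=0$ by Lemma \ref{t:Antilocal}. By the Hahn--Banach theorem, there are $z_n\in C_c^\infty(\omega_0)$ such that
\[
(1-\chi)Gz_n\to(1-\chi)J\sqrt{2q}\qquad\text{in }C^\infty .
\]
By \eqref{Qout}, $(1-\chi)^2(q-Q(\eta_0)[z_n])\to0$. The function
\[
z_n'=\big(1-(1-\chi)^2\big)\big(q-Q(\eta_0)[z_n]\big)
\]
belongs to $C_c^\infty(\omega)$, and $Q(\eta_0)[z_n]+z_n'\to q$. Steps 1 and 2 complete the proof.
\end{proof}

\begin{lemma}\label{t:Splitting}
Let $u$ be a smooth solution of \eqref{Sys} on $[0,T]$, with any pressure $P\in C([0,T];C^\infty(\T^d))$. Then $u(0)\reach_Tu(T)$.
\end{lemma}

\begin{proof}
Put $t_i=iT/n$ and $q_i=\int_{t_i}^{t_{i+1}}P\,dt$. On $[t_i,t_{i+1}]$, the path $u(t)-(0,\int_{t_i}^tP\,dt',0)$ solves the system with $\rho=1$ and no pressure, up to $O(1/n)$. After this interval, insert one of the same length on which $\rho=0$ and the pressure is $nq_i/T$. There the path moves linearly to $u(t_{i+1})$.

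The resulting paths on $[0,2T]$ satisfy the hypotheses of Proposition \ref{t:Stability} with $\Lambda=1$. So the exact solutions starting at $u(0)$ have endpoints $u_n\to u(T)$. Each consists of $n$ free evolutions, of total duration $T$, alternating with translations by $(0,q_i,0)$. For fixed $n$, Lemma \ref{t:Impulse} gives $u(0)\reach_Tu_n$.
\end{proof}

\subsection{Rearrangement by potential flows}

Let $\mathcal F$ be the real span of the gradients of the real and imaginary parts of
\[
\phi_k=e^{ik\cdot x}\cosh(|k|(y+b)),\qquad k\in\Z^d .
\]
These fields are divergence-free and tangent to the bottom.

\begin{lemma}\label{t:Stir}
Let $\Phi_s:\Omega_{\eta_0}\to\Omega_{\eta_s}$ be a family defining a rearrangement, and let $\Omega'\subset\Omega_{\eta_0}$ be a compact set that does not meet the bottom. Then $\Phi_s$ is a limit of flows of piecewise constant curves in $\mathcal F$, uniformly on $[0,1]\times\Omega'$ together with all space derivatives.
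\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the closure in $C^\infty(\T^d\times(-b,\infty))$ of the Lie algebra generated by $\mathcal F$. We claim that $\mathfrak g$ contains every divergence-free field with zero flux through the horizontal tori. We may work with its complexification. A direct computation gives the Stokes drift
\[
[\nabla\phi_k,\nabla\phi_{-k}]=-2i|k|^2\cosh(2|k|(y+b))\,(k,0).
\]
We take for $k$ the multiples of a coordinate vector.

The functions $\cosh(2j(y+b))$, $j\ge1$, span a dense subspace of $C^\infty(-b,\infty)$. Indeed, in the variable $\zeta=\cosh(2(y+b))>1$ they are the Chebyshev polynomials of positive degree. Their span consists of the polynomials with zero mean on $[-1,1]$ for the Chebyshev weight. A function in $C_c^\infty(1,\infty)$, extended by zero, is a limit of polynomials in $C^\infty(\R)$, and their means tend to zero. This proves the density. So $\mathfrak g$ contains every shear $f(y)e$ with $e$ horizontal.

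For $k\ne0$ we have
\[
[f(y)e,\nabla\phi_k]=i(k\cdot e)f\,\nabla\phi_k-|k|\sinh(|k|(y+b))f'(y)\,e^{ik\cdot x}e ,
\]
and the hyperbolic sine does not vanish for $y>-b$. With $e$ parallel to $k$, we get divergence-free fields $e^{ik\cdot x}Y(y)$ with arbitrary vertical component. With $e$ orthogonal to $k$, we get all those with zero vertical component. Expansion in Fourier series proves the claim.

The generator of $\Phi_s$ is divergence-free and tangent to the bottom. Extend its horizontal part smoothly above $\Gamma_{\eta_s}$, and recover the vertical part by integrating the divergence condition from the bottom. By the claim, this gives a continuous curve in $\mathfrak g$, which we approximate by a piecewise constant one.

It remains to use the classical product formulas; compare \cite{AS2}. On compact sets where the flows are defined, the flow of $Y_1+Y_2$ is the limit of $(e^{sY_1/n}e^{sY_2/n})^n$. The flow of $[Y_1,Y_2]$ is the limit of the $n$th powers of the group commutators of the two flows at time $\sqrt{s/n}$. The intermediate compositions converge uniformly as well. The convergence includes space derivatives, since the same formulas apply to the fields prolonged to jets. Induction on the length of brackets, and continuous dependence of a flow on its field, finish the proof.
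\end{proof}

Say that $u_0=(\eta_0,\psi_0,\bc_0)$ and $u_1=(\eta_1,\psi_1,\bc_1)$ are \emph{related} if $\bc_0$ vanishes near the bottom and $\bc_1\circ\Phi=\bc_0$ for some rearrangement $\Phi:\Omega_{\eta_0}\to\Omega_{\eta_1}$. This is an equivalence relation among triples whose scalars vanish near the bottom, and solutions of \eqref{Sys} stay in one class.

\begin{proposition}\label{t:Approx}
Let $u_0$ and $u_1$ be related, and let $T>0$. There are controlled trajectories of duration exactly $T$ that start at $u_0$ and whose endpoints tend to $u_1$ in $C^\infty$.
\end{proposition}

\begin{proof}
We first show that $u_0\reach_0u_1$. Apply Lemma \ref{t:Stir} with $\Omega'$ a neighborhood in $\Omega_{\eta_0}$ of $\Gamma_{\eta_0}\cup\operatorname{supp}\bc_0$. Along a sufficiently accurate approximating flow, the image of $\Gamma_{\eta_0}$ remains a graph. The flow is then defined on all of $\Omega_{\eta_0}$, since particles stay between this graph and the bottom. Reparametrize each piece so that the velocity is smooth in time.

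We obtain a path $\bar u$ on $[0,1]$, in which $\bar\psi$ is the trace of the velocity potential and $\bar\bc$ is transported from $\bc_0$. The endpoint $(\bar\eta,\bar\bc)(1)$ is as close as we wish to $(\eta_1,\bc_1)$. The path satisfies the first and third equations of the $0$-system, and the second equation defines a smooth pressure on $\T^d$.

With this pressure, $\bar u$ solves the $\delta$-system up to $O(\delta)$. By Proposition \ref{t:Stability}, the exact solution $(\eta^\delta,\psi^\delta,\bc^\delta)$ with the same initial value converges to $\bar u$ as $\delta\to0$. Now
\[
t\mapsto(\eta^\delta,\delta^{-1}\psi^\delta,\bc^\delta)(t/\delta),\qquad 0\le t\le\delta,
\]
satisfies \eqref{F13} for the original system. So it solves \eqref{Sys} with some pressure on $\T^d$. We apply Lemma \ref{t:Splitting} to it, and Lemma \ref{t:Impulse} to reset $\psi$ at both ends. This gives $u_0\reach_\delta(\eta^\delta(1),\psi_1,\bc^\delta(1))$. Letting $\delta\to0$, and then improving the approximating flow, we get $u_0\reach_0u_1$.

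Next, $u\reach_{T'}u$ for every $T'>0$ and every $u$ in the class. Indeed, for large $n$ the free solution from $u$ exists for time $T'/n$. Its endpoint $u'$ is related to $u$, so $u'\reach_0u$. We repeat this $n$ times.

Finally, choose $0<t_0<T$ such that the free solution through $u_1$ exists on $[-t_0,t_0]$, and let $u_1^-$ be its value at $-t_0$. We have shown that $u_0\reach_{T-t_0}u_1^-$. We extend each of the corresponding trajectories by free evolution until its duration is exactly $T$.
\end{proof}

\section{Controllability of the full hydroelastic and capillary waves}\label{s:Full}

\begin{proof}[Proof of Theorem \ref{t:Main}]
\emph{The data.} Represent the initial state by $u_{in}=(\eta_{in},\psi_{in},\bc_{in})$ as in \eqref{vDef}, with $j_0=0$ in case (3). Add the passive markers $(\vartheta,\vartheta\iota)$, where $\iota$ is an embedding of $\T^d\times\R$ in a Euclidean space and $\vartheta$ is a cut-off equal to $1$ near $\Omega'$ and to $0$ near the bottom. Put
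\[
u_{end}=\big(\eta_{end},\ G(\eta_{end})^{-1}(v_{end}\cdot N),\ \bc_{in}\circ\Phi^{-1}\big).
\]
By \eqref{m0}, $\Phi^*\bM_0-\bM_0$ is a gradient. So the velocity defined by $u_{end}$ satisfies \eqref{Kelvin}. It has the same normal component as $v_{end}$, so their difference is a harmonic gradient tangent to the boundary. Thus $u_{end}$ represents $(\eta_{end},v_{end})$, and it is related to $u_{in}$.

\emph{The reference trajectory.} We construct a solution $\bar u$ on $[T/2,T]$, going backward from $\bar u(T)=u_{end}$. On a short interval $[T',T]$ we use a pressure $\beta z_0$ as in (H2), with $\beta(T')=\beta(T)=0$. The class of $\bar u(T')$ contains an element whose surface is $\eta_*$, from Lemma \ref{t:Escape}. Proposition \ref{t:Approx}, applied backward in time, extends $\bar u$ to $[T/2,T']$ in such a way that $\bar\eta(T/2)$ is close to $\eta_*$. Then (H1) and (H2) hold on $[T/2,T]$. The pressure $\bar P$ is continuous in time, is supported in $\omega$, and vanishes at $T/2$ and $T$. We now keep $\bar u$ fixed.

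\emph{Exact control near $\bar u$.} Let $\chi_1\in C_c^\infty((T/2,T)\times\omega)$ equal $1$ on the compact set of Proposition \ref{t:RightInverse}. For $\dot u=(h,\dot\psi,\dot\bc)$, define
\[
\mathcal G(\dot u,q)=\Big(\p_t(\bar u+\dot u)-F(\bar u+\dot u)-(0,\bar P+\chi_1q,0),\ \ \dot u(T/2),\ \ (h,\dot\psi)(T)\Big).
\]
Then $\mathcal G(0)=0$. Near $0$, the derivative $\mathcal G'$ has a tame right inverse: solve the linear Cauchy problem by Lemma \ref{t:Energy}, and correct the final surface data by Proposition \ref{t:RightInverse}. Theorem \ref{t:Nash} therefore applies, with $m$ as large as we wish.

Consequently, for every smooth $u'$ close enough to $\bar u(T/2)$, the equation
\[
\mathcal G(\dot u,q)=\big(0,\ u'-\bar u(T/2),\ 0\big)
\]
has a smooth solution. Its norm at level $3m$ tends to zero as $u'\to\bar u(T/2)$. The function $u=\bar u+\dot u$ solves \eqref{Sys} with a pressure supported in $\omega$. It starts at $u'$, its components $(\eta,\psi)(T)$ are exactly those of $u_{end}$, and $\bc(T)$ is close to $\bc_{end}$.

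\emph{Conclusion.} Since $\bar u(T/2)$ is related to $u_{in}$, Proposition \ref{t:Approx} gives a controlled trajectory on $[0,T/2]$ from $u_{in}$ to a point $u'$ as close as we wish to $\bar u(T/2)$. We continue it by the solution just found. The total pressure has the stated support and regularity. Uniqueness follows from Proposition \ref{t:Stability} and the equivalence of \eqref{Euler} and \eqref{Sys}.

Since $\eta_t=G\psi$, we obtain (1). The velocity depends continuously on $u$, which gives the first half of (2). The markers at time $T$ are $(\vartheta,\vartheta\iota)\circ(\Phi_T^v)^{-1}$, and they are close to $(\vartheta,\vartheta\iota)\circ\Phi^{-1}$ in as high a norm as we wish. Dividing the second by the first shows that $(\Phi^v_T)^{-1}$ is close to $\Phi^{-1}$ near $\Phi(\Omega')$. This gives the second half of (2). In case (3) the velocity does not depend on $\bc$, so $v(T)=v_{end}$.
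\end{proof}

\appendix

\section{Function spaces and estimates}

\subsection{Tame estimates}\label{s:Tame}

Products, derivatives and traces satisfy tame estimates with their usual orders. After flattening, so do the solution operators of the Neumann and mixed boundary problems for the Laplacian in $\Omega_\eta$; see \cite[Part II, \S3.3]{Ha} and \cite[\S2]{La}. Differentiating the flattened equations shows that their derivatives with respect to $\eta$ have the same orders. In particular, for $m$ large, $F$ is a smooth map from level $a+m$ to level $a$. When $\|u\|_m$ is bounded and $\eta+b$ is bounded below,
\begin{equation}\label{Second}
\|F''(u)[u_1,u_2]\|_a\le C_a\Big(\|u_1\|_{a+m}\|u_2\|_m+\|u_1\|_m\|u_2\|_{a+m}+(1+\|u\|_{a+m})\|u_1\|_m\|u_2\|_m\Big).
\end{equation}

It is enough to prove \eqref{Tame} for $a$ in an arithmetic progression starting at $a_0$. Indeed, given a real $a>a_0$, let $a'\ge a$ be the next level of the progression, and define $R$ by $R^{a'-a_0}=|u|_{a'+\ell}$. Then
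\[
\|\mathcal Tf\|_{s}\lesssim\|(R+|D|)^{s-a_0}f\|_{a_0+\gamma}
\]
for $s=a_0$ and $s=a'$. By interpolation this also holds for $s=a$, which is \eqref{Tame} with $\ell$ increased by the step of the progression. Functions on $S$ are treated by extending them to a torus.

\subsection{Estimates for the pseudo-differential operators}

For smooth $\eta$, $G(\eta)$ is a pseudo-differential operator of order one with principal symbol $\lambda_G$. Each of its seminorms is bounded in terms of finitely many derivatives of $\eta$ and a lower bound for the depth; see \cite{La,LaBook}. We use this only at fixed Sobolev levels, in \eqref{Dissip} and \eqref{Observe}. The higher levels are handled as follows.

Let $\mathcal T(\mathbf a)$ depend on a finite family $\mathbf a$ of functions on $\T^d$, and suppose that it commutes with simultaneous translation of $\mathbf a$ and of its argument. Call it \emph{regular from $H^p$ to $H^q$} if, for some $\ell$, it is a smooth function of $\mathbf a\in H^\ell$ in operator norm, with all derivatives bounded when $\mathbf a$ is bounded and the depth is bounded below.

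Differentiating the translation identity writes $\p^\alpha(\mathcal T(\mathbf a)f)$ as a sum of terms
\[
\mathcal T^{(j)}(\mathbf a)[\p^{\alpha_1}\mathbf a,\dots,\p^{\alpha_j}\mathbf a]\,\p^{\alpha_0}f,\qquad\alpha_0+\dots+\alpha_j=\alpha .
\]
By the interpolation inequalities and Appendix \ref{s:Tame}, it follows that
\begin{equation}\label{Regular}
\|\mathcal T(\mathbf a)f\|_{H^{q+a}}\lesssim\|f\|_{H^{p+a}}+\|\mathbf a\|_{H^{a+\ell+1}}\|f\|_{H^p},\qquad a\ge0 .
\end{equation}
The same argument applies to the derivatives of $\mathcal T$, so $\mathcal T$ is also regular from $H^{p+a}$ to $H^{q+a}$.

\begin{lemma}\label{t:DN}
The operators $G$, $G'(\eta)[\eta_t]$ and $GV\cdot\nabla-\dv(VG\,\cdot)$ are regular from $H^{\frac12}$ to $H^{-\frac12}$. On functions with zero mean, $G^{-1}$ is regular in the opposite direction. The commutator $[G,\chi]$ is regular from $H^{-\frac12}$ to itself. If $\mathcal T$ is regular, so is $[|D|^{\frac12},\mathcal T]$, between the same spaces.
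\end{lemma}

\begin{proof}
With $\phi=Hw$, we have $(Gw,w)=\int_S\mathsf P\nabla_S\phi\cdot\nabla_S\phi$. The matrix $\mathsf P$ is symmetric and positive, and is a smooth function of $(y',\eta,\nabla\eta)$. The Lax--Milgram theorem gives the assertions on $G$, its derivative and its inverse.

For smooth $w$, Green's formula gives
\[
2(Gw,V\cdot\nabla w)=2\int_S\mathsf P\nabla_S\phi\cdot\nabla_S\big((V(x),0)\cdot\nabla_S\phi\big).
\]
After an integration by parts in $x$, the right side is a quadratic form in $\nabla_S\phi$ whose coefficients involve only $V,\nabla V,\mathsf P$ and $\nabla_x\mathsf P$. Polarization gives the assertion on $GV\cdot\nabla-\dv(VG\,\cdot)$.

Let $\mathcal T_j$ be this operator when $V$ is $\chi$ times the $j$th coordinate vector. Then
\[
[G,\chi]\p_j=\mathcal T_j+(\p_j\chi)G+\chi\,G'(\eta)[\p_j\eta].
\]
Every element of $H^{-1/2}$ is a constant plus the divergence of a field in $H^{1/2}$, so the assertion on $[G,\chi]$ follows.

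Finally, $|D|^{1/2}=c\int_{\R^d}(1-\mathsf t_\zeta)|\zeta|^{-d-1/2}d\zeta$, where $\mathsf t_\zeta$ is translation by $\zeta$. The commutator $[\mathsf t_\zeta,\mathcal T]=(\mathcal T(\mathsf t_\zeta\mathbf a)-\mathcal T(\mathbf a))\mathsf t_\zeta$ and its derivatives in $\mathbf a\in H^{\ell+1}$ are $O(\min(1,|\zeta|))$. So the integral converges in operator norm.
\end{proof}

\begin{lemma}\label{t:Powers}
There is $\ell$ such that for every even $k$, with $a=k\mu$, and for $\alpha\in\{0,\frac14\}$,
\begin{gather*}
\|A^kU\|_0+\|[\p_t+\rho\mV-\theta\mD,A^k]U\|_0\lesssim\|U\|_a+|u|_{a+\ell}\|U\|_0,\\
\|U\|_{a+\alpha}\lesssim\|A^kU\|_\alpha+|u|_{a+\ell}\|U\|_0 .
\end{gather*}
\end{lemma}

\begin{proof}
We have $A^2=-\operatorname{diag}(GK,KG)$ and
\[
[\mV,A](h,w)=\big(\dv(VGw)-G(V\cdot\nabla w),\ K\dv(Vh)-V\cdot\nabla Kh\big).
\]
Take $\mathbf a=(\eta,\eta_t,\rho V,\chi)$. By Lemma \ref{t:DN}, the operators $A$, $\p_tA$ and $[\rho\mV,A]$ are regular from $\mH^\mu$ to $\mH^0$. Likewise $[\mD,A^2]$ is regular from $\mH^{2\mu}$ to $\mH^0$, and $A^{-1}$ is regular from $\mH^0$ to $\mH^\mu$.

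The commutator with $A^k$ is a sum of products of these finitely many operators. We apply \eqref{Regular} to one factor at a time, and use
\[
|u|_{\ell+i}|u|_{\ell+j}\lesssim|u|_{\ell+i+j},\qquad |u|_{\ell+i}\|U\|_j\le\e\|U\|_{i+j}+C_\e|u|_{\ell+i+j}\|U\|_0\quad(i>0).
\]
This gives the first estimate, with $\ell$ independent of $k$. Applying \eqref{Regular} to $A^{-1}$ repeatedly, we get
\[
\|U\|_{a+\alpha}\lesssim\|A^kU\|_\alpha+\sum_{j=1}^{k-1}|u|_{\ell+\alpha+(k-j)\mu}\|A^jU\|_0 .
\]
The same two inequalities absorb the sum.
\end{proof}

\subsection{Nash--Moser--H\"ormander theorem}

Let $\mathsf E_a$ and $\mathsf F_a$, $a\ge0$, be finite products of spaces $H^{a+s}$, $L^\infty(0,T;H^{a+s})$ and $W^{1,\infty}(0,T;H^{a+s})$ on $\T^d$ or $S$. The shifts $s$ are fixed, and zero mean may be imposed on the factors on $\T^d$.

\begin{theorem}[{\cite[Theorem 2.1]{BH}}]\label{t:Nash}
Let $m,L\ge1$. Let $\mathcal G$ be defined on the ball $\|u\|_{\mathsf E_m}<1/L$. Suppose that for every $a\ge0$ it is of class $C^2$ from this ball in $\mathsf E_{a+m}$ to $\mathsf F_a$, and that $\mathcal G''$ satisfies \eqref{Second}. Suppose that for smooth $u$ in the ball, $\mathcal G'(u)$ has a right inverse $\Psi(u)$ on smooth elements, with
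\[
\|\Psi(u)f\|_{\mathsf E_a}\le C_a\big(\|f\|_{\mathsf F_a}+(1+\|u\|_{\mathsf E_{a+3m}})\|f\|_{\mathsf F_0}\big),\qquad a\ge m .
\]
Assume that $C_a\le L$ for $a\le6m$ in both estimates. Then for every smooth $f$ with $\|f\|_{\mathsf F_{3m+1}}\le cL^{-3}$, there is a smooth $u$ such that
\[
\mathcal G(u)=\mathcal G(0)+f,\qquad\|u\|_{\mathsf E_{3m}}\le CL\|f\|_{\mathsf F_{3m+1}} .
\]
The constants $c$ and $C$ depend only on $m$ and the scales.
\end{theorem}

In the notation of \cite{BH}, this is the case $a_0=\mu=a_1=m$, $\alpha=\beta=3m$, $a_2=6m$, together with the explicit radius and the higher regularity statement given there. The smoothing operators are Fourier truncations. The extra derivative on $f$ bounds the square sum of the norms of its dyadic blocks.

To include functions on $S$, let $\mathsf e$ be a linear extension operator to a torus, bounded at all levels, and let $\mathsf r$ be the restriction. We apply \cite{BH} to $(u,u')\mapsto\mathsf e\,\mathcal G(\mathsf ru)+(1-\mathsf e\mathsf r)u'$, whose derivative has the right inverse $f\mapsto(\mathsf e\Psi\mathsf rf,f)$.

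In our applications the unknowns are Lipschitz in time and the sources are bounded in time. The time derivative of a solution of the linearized equation is estimated from the equation. The fixed loss in the right inverse is absorbed by shifting the scale $\mathsf F_a$, and then every large $m$ is admissible.

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).

\bibitem{AS2} A. Agrachev and A. Sarychev, Control in the spaces of ensembles of points, \emph{SIAM J. Control Optim.} 58 (2020).

\bibitem{Al} T. Alazard, Stabilization of the water-wave equations with surface tension, \emph{Ann. PDE} 3 (2017).

\bibitem{ABH} T. Alazard, P. Baldi and D. Han-Kwan, Control of water waves, \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem{BH} P. Baldi and E. Haus, A Nash--Moser--H\"ormander implicit function theorem with applications to control and Cauchy problems for PDEs, \emph{J. Funct. Anal.} 273 (2017); arXiv:1609.00213.

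\bibitem{BHM} P. Baldi, E. Haus and R. Montalto, Controllability of quasi-linear Hamiltonian NLS equations, \emph{J. Differential Equations} 264 (2018).

\bibitem{Co} J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, \emph{J. Math. Pures Appl.} 75 (1996).

\bibitem{DZ} Q. Ding and J.-C. Zhao, Stabilization of gravity-capillary water waves with constant vorticity, arXiv:2611.02570.

\bibitem{GSU} T. Ghosh, M. Salo and G. Uhlmann, The Calder\'on problem for the fractional Schr\"odinger equation, \emph{Anal. PDE} 13 (2020).

\bibitem{Gl} O. Glass, Exact boundary controllability of 3-D Euler equation, \emph{ESAIM Control Optim. Calc. Var.} 5 (2000).

\bibitem{GH1} O. Glass and T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches, \emph{J. Math. Pures Appl.} 93 (2010).

\bibitem{GH2} O. Glass and T. Horsin, Prescribing the motion of a set of particles in a three-dimensional perfect fluid, \emph{SIAM J. Control Optim.} 50 (2012).

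\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982).

\bibitem{HP} E. Haus and S. Pasquali, Controllability for 2D water waves: effects of bottom topography and constant vorticity, arXiv:2609.09014.

\bibitem{KNS} S. Kuksin, V. Nersesyan and A. Shirikyan, Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, \emph{Geom. Funct. Anal.} 30 (2020).

\bibitem{La} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{LaBook} D. Lannes, \emph{The Water Waves Problem}, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

\bibitem{LLR} C. Laurent, F. Linares and L. Rosier, Control and stabilization of the Benjamin--Ono equation in $L^2(\T)$, \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{LP} M. Lewicka and M. R. Pakzad, Convex integration for the Monge--Amp\`ere equation in two dimensions, \emph{Anal. PDE} 10 (2017).

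\bibitem{LY} J. Li and S. Yang, Stabilization of hydroelastic waves in deep water, arXiv:2609.21769.

\bibitem{Ne} V. Nersesyan, Approximate controllability of nonlinear parabolic PDEs in arbitrary space dimension, \emph{Math. Control Relat. Fields} 11 (2021).

\bibitem{PT} P. I. Plotnikov and J. F. Toland, Modelling nonlinear hydroelastic waves, \emph{Philos. Trans. R. Soc. A} 369 (2011).

\bibitem{RR} R. M. Reid and D. L. Russell, Boundary control and stability of linear water waves, \emph{SIAM J. Control Optim.} 23 (1985).

\bibitem{To} J. F. Toland, Steady periodic hydroelastic waves, \emph{Arch. Ration. Mech. Anal.} 189 (2008).

\bibitem{WY} L. Wan and J. Yang, Exact controllability of two-dimensional hydroelastic waves, arXiv:2603.01646.

\bibitem{Yao} P.-F. Yao, On the observability inequalities for exact controllability of wave equations with variable coefficients, \emph{SIAM J. Control Optim.} 37 (1999).

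\bibitem{Zhu} H. Zhu, Control of three dimensional water waves, \emph{Arch. Ration. Mech. Anal.} 236 (2020).

\end{thebibliography}

\end{document}
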